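# A spectral gap beyond Re s = 1/2 for the zeta function of z² + c, for every c < −2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu proved that for $c<-3.75$ the dynamical zeta function of $z^2+c$ has finitely many zeros in each half-plane $\operatorname{Re}s>\frac12+\varepsilon$. We prove that for every $c<-2$ there is $\beta>0$ such that it has finitely many zeros in $\operatorname{Re}s\ge\frac12-\beta$. This follows from a spectral gap theorem for analytic iterated function systems which assumes no pointwise separation of the phase derivatives.

## 1. Introduction

Let $c<-2$ and $\frac12(1+\sqrt{1-4c})<R<-c$. The inverse branches $g_\pm(z)=\pm\sqrt{z-c}$ of $z^2+c$ map $\mathbb D_R=\{|z|<R\}$ onto sets with disjoint closures in $\mathbb D_R$. Let $[g_\pm']$ be the holomorphic extension of $|g'_\pm|$ from the real axis. The operator $\mathcal L_s\Psi=\sum_\pm[g_\pm']^s\,\Psi\circ g_\pm$ is trace class on the Bergman space of $g_+(\mathbb D_R)\cup g_-(\mathbb D_R)$. The dynamical zeta function is the entire function
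$$Z_c(s)=\det(1-\mathcal L_s).$$
Let $\delta$ be the Hausdorff dimension of the Julia set.

### Previous results

- Naud [N] proved that for each $c<-2$ there is $\varepsilon>0$ such that $s=\delta$ is the only zero in $\operatorname{Re}s>\delta-\varepsilon$. Oh and Winter [OW] obtained such strips for more general hyperbolic rational maps.
- Fu [Fu] proved that for $c<-3.75$ and every $\varepsilon>0$ there are finitely many zeros in $\operatorname{Re}s>\frac12+\varepsilon$, and conjectured the same for a much larger range of $c$.

To my knowledge these are the best known results for $Z_c$. Asymptotic gaps for general iterated function systems were obtained in [AFW, FW] under a separation hypothesis called minimal captivity. Gaps beyond the unitarity axis are known for convex cocompact hyperbolic surfaces (Bourgain and Dyatlov [BD]; see also [DZw, CD]) and for planar obstacle scattering (Vacossin [V]). In those settings the dynamics on the trapped set is invertible, which we do not assume.

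### New results

**Theorem 1.** *For every $c<-2$ there is $\beta=\beta(c)>0$ such that $Z_c$ has only finitely many zeros in $\operatorname{Re}s\ge\frac12-\beta$.*

This proves Fu's conjecture on the whole range $c<-2$, and moves the boundary strictly to the left of $\frac12$. It improves the results above whenever $\delta>\frac12$. According to the numerics in [Fu], this includes $-4.6<c<-2$. Our $\beta$ is not explicit.

Theorem 1 is a case of a general result. Let $\mathcal A$ be a finite alphabet with at least two letters, and let $\mathbb D$ be the unit disc. Let $g_i:\mathbb D\to\mathbb D$, $i\in\mathcal A$, be injective holomorphic maps, real on $(-1,1)$, whose images have pairwise disjoint closures contained in $\mathbb D$. For a word $w=w_1\cdots w_n$ put $g_w=g_{w_n}\circ\cdots\circ g_{w_1}$. Let $\phi_w$ be the holomorphic extension of $\log|g_w'|$ from $(-1,1)$, and put
$$\xi_w=\phi_w'=g_w''/g_w',\qquad \mathcal L_s\Psi=\sum_{i\in\mathcal A}e^{s\phi_i}\,\Psi\circ g_i .$$
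For an infinite word $\alpha$ the limit $\xi_\alpha=\lim_n\xi_{\alpha_1\cdots\alpha_n}$ exists (§2). We assume:

**(N)** If two infinite words $\alpha,\alpha'$ have different first letters, then $\xi_\alpha\not\equiv\xi_{\alpha'}$.

**Theorem 2.** *Assume (N). There are $\beta,\tau_0>0$ such that, if $\operatorname{Re}s\ge\frac12-\beta$ and $|\operatorname{Im}s|\ge\tau_0$, then $\mathcal L_s\Psi=\Psi$ has no nonzero solution holomorphic on $\mathbb D$.*

Conditions like (N) appear, for other purposes, in [BKT, GS]. Some hypothesis is needed: for affine maps with a common ratio, $\Psi=1$ is a solution for an unbounded set of $s$ with $\operatorname{Re}s=\delta$.

### Method

Fu needs the graphs of the functions $\xi_\alpha$ to be disjoint over the Julia set. Condition (N) allows crossings and tangencies, and three new ingredients deal with them.

1. The number of overlapping graphs always grows subexponentially (§3). This is the analogue of Faure's partial captivity [Fa], which for circle maps is known for generic roof functions [NTW].
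2. The fractal uncertainty principle holds when one of the two sets has holes at only a positive proportion of scales, these scales depending on the point (§5).
3. For ergodic measures of dimension greater than $\frac12$, typical orbits do not approach the overlaps too quickly (§6).

Apart from classical facts, we quote two results, both stated in §5: the existence of Bourgain–Dyatlov damping functions, and Shmerkin's inverse theorem.

## 2. Preliminaries

Implied constants may depend on the system and on parameters that have been fixed. An estimate containing a factor such as $r^{-\varepsilon}$ holds for every $\varepsilon>0$, with a constant depending on $\varepsilon$, unless $\varepsilon$ has been fixed. We use $\hat f(t)=\int e^{-2\pi it\xi}f(\xi)\,d\xi$.

### Distortion

Fix $R_0<R_1<1$ with $g_i(\mathbb D)\subset\mathbb D_{R_0}$ for all $i$. Put $I=[-R_0,R_0]$ and $\gamma_w=|g_w'(0)|$. By the theorems of Koebe and Schwarz–Pick there is $\lambda_0>0$ such that
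$$|g_w'|\asymp\gamma_w\ \text{ on }\overline{\mathbb D}_{R_1},\qquad \gamma_{vw}\asymp\gamma_v\gamma_w,\qquad e^{-C|w|}\le\gamma_w\le Ce^{-\lambda_0|w|}.\tag{2.1}$$
Let $S_w=\xi_w'-\frac12\xi_w^2$ be the Schwarzian derivative of $g_w$. By Koebe's theorem, $\xi_w$ and $S_w$ are bounded on compact subsets of $\mathbb D$, uniformly in $w$. The chain rule gives
$$\xi_{vw}=\xi_v+g_v'\cdot\xi_w\circ g_v,\qquad S_{vw}=S_v+(g_v')^2\,S_w\circ g_v.\tag{2.2}$$
Hence $\xi_\alpha$ and $S_\alpha$ exist for infinite words. For finite $v$ and finite or infinite $\alpha$,
$$\|\xi_{v\alpha}-\xi_v\|_{C^k(I)}\lesssim_k\gamma_v,\qquad \|S_{v\alpha}-S_v\|_{C^k(I)}\lesssim_k\gamma_v^2.\tag{2.3}$$

### Counting words

Let $J\subset I$ be the limit set and $\delta\in(0,1)$ its dimension. It is standard [Fal, Chapters 4–5] that $J$ carries an Ahlfors $\delta$-regular probability measure giving $g_w(J)$ mass $\asymp\gamma_w^\delta$. Fix $x_0\in J$ and write $y_w=g_w(x_0)$.

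A *family at scale $r$* is a list $F$ of words with $\gamma_w\asymp r$, in which each word occurs $O(1)$ times. The sets $g_w(J)$, $w\in F$, then have bounded overlap. Therefore, for $L\ge1$,
$$\text{an interval of length }Lr\text{ meets }O(L^\delta)\text{ of the intervals }g_w(I),\ w\in F.\tag{2.4}$$
In particular $|F|\lesssim r^{-\delta}$.

Choose $c_0>0$ such that adding one letter at either end of a word multiplies $\gamma_w$ by at least $c_0$. Put $W(r)=\{w:c_0r\le\gamma_w\le r\}$. Let $\mathcal P(r)\subset W(r)$ consist of the words with $\gamma_w\le r$ whose proper prefixes $v$ all have $\gamma_v>r$. Every infinite word has exactly one prefix in $\mathcal P(r)$.

For $x\in J$ put $\Gamma_x=\{\xi_\alpha(x):\alpha\in\mathcal A^{\mathbb N}\}$. By (2.3) and (2.4),
$$\Gamma_x\text{ is covered by }O(\rho^{-\delta})\text{ intervals of length }\rho\qquad(0<\rho<1).\tag{2.5}$$

A set $X\subset\mathbb R$ is *$\nu$-porous* if every bounded interval $I'$ contains an interval of length $\nu|I'|$ disjoint from $X$. By regularity of $J$ and (2.1), there is $\nu_0>0$ such that all affine images of all the sets $g_w(J)$ are $\nu_0$-porous.

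### The shift

Let $\sigma$ be the left shift on $\Sigma=\mathcal A^{\mathbb Z}$. Define the continuous functions
$$x(\omega)=\lim_{n\to\infty} y_{\omega_{-n}\cdots\omega_0},\qquad \xi(\omega)=\xi_{\omega_1\omega_2\cdots}(x(\omega)),$$
$$\Delta(\omega)=\min\{|\xi(\omega)-\xi_\alpha(x(\omega))|:\ \alpha\in\mathcal A^{\mathbb N},\ \alpha_1\ne\omega_1\}.$$
The point $x(\omega)$ determines $(\omega_j)_{j\le0}$. If $\omega,\omega'$ agree at all indices $\le i$, where $i\ge0$, and differ at $i+1$, then (2.2) gives
$$|\xi(\omega)-\xi(\omega')|\gtrsim\gamma_{\omega_1\cdots\omega_i}\,\Delta(\sigma^i\omega).\tag{2.6}$$

For an invariant probability measure $\mu$, let $h(\mu)$ be its entropy, and put
$$\lambda(\mu)=-\int\log|g'_{\omega_1}(x(\omega))|\,d\mu\ge\lambda_0,\qquad \dim\mu=h(\mu)/\lambda(\mu).$$
For a finite word $a$, let $\mu_a$ be the invariant probability measure on the periodic orbit $\cdots aaa\cdots$. Neighbourhoods of measures are weak-* neighbourhoods.

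**Lemma 2.1.** *For every invariant $\mu$ and $\varepsilon>0$ there is a neighbourhood $\mathcal O$ of $\mu$ such that $\#\{a\in W(r):\mu_a\in\mathcal O\}\le r^{-\dim\mu-\varepsilon}$ for small $r$.*

*Proof.* Given a small $\varepsilon'>0$, choose $k$ and positive $k$-step Markov transition probabilities $p$ with
$$-\int\log p(\omega_1\mid\omega_{1-k}\cdots\omega_0)\,d\mu<h(\mu)+\varepsilon'.$$
Let $\mathcal O$ consist of the measures for which this integral is less than $h(\mu)+\varepsilon'$ and whose exponent $\lambda$ exceeds $\lambda(\mu)-\varepsilon'$. If $a\in W(r)$ and $\mu_a\in\mathcal O$, then $|a|\le(\log\frac1r+C)/(\lambda(\mu)-\varepsilon')$. Moreover $a$ has probability $\gtrsim e^{-|a|(h(\mu)+\varepsilon')}$ under the Markov chain. So there are $O(e^{n(h(\mu)+\varepsilon')})$ such words of length $n$. Sum over $n$ and take $\varepsilon'$ small. ∎

### Theorem 2 implies Theorem 1

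After rescaling $\mathbb D_R$ to $\mathbb D$, the maps $g_\pm$ form a system as above. We check (N) in the original coordinate.

Let $\Omega=\mathbb C\setminus\big((-\infty,c]\cup[c^2+c,\infty)\big)$. Since $c^2+c>|c|$, this domain contains $0$ and $|c|$, and $g_\pm$ map it injectively into itself. By the theorems of Koebe and Vitali, every $\xi_\alpha$ extends holomorphically to $\Omega$, and
$$\xi_{\pm\alpha}(z)=-\frac1{2(z-c)}\pm\frac{\xi_\alpha(\pm\sqrt{z-c})}{2\sqrt{z-c}}.\tag{2.7}$$
Here $\pm\alpha$ is the letter $\pm$ followed by $\alpha$. Since $0\in\Omega$, formula (2.7) shows that $\xi_{\alpha'}(z)\to-\infty$ as $z\downarrow c$, for every infinite word $\alpha'$.

If $\xi_{+\alpha}\equiv\xi_{-\alpha'}$, then (2.7) gives $\xi_\alpha(y)=-\xi_{\alpha'}(-y)$ for $0<y<|c|$. As $y\uparrow|c|$, the left side stays bounded and the right side does not. So (N) holds.

A zero of $Z_c$ gives a nonzero solution of $\Psi=\mathcal L_s\Psi$, and this equation extends $\Psi$ to $\mathbb D_R$. In the setting of Theorem 2 there is never a nonzero solution with $\operatorname{Re}s>\delta$, because
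$$\sup_I|\Psi|\lesssim_s\sum_{|w|=n}\gamma_w^{\operatorname{Re}s}\sup_I|\Psi|\longrightarrow0.\tag{2.8}$$
So Theorem 2 confines the zeros with $\operatorname{Re}s\ge\frac12-\beta$ to a compact set. As $Z_c$ is entire and not identically zero, Theorem 1 follows.

From now on we assume (N).

## 3. Overlaps are subexponential

For $\Lambda\ge1$ put
$$N_n(\Lambda)=\sup_{y\in J,\ \xi\in\mathbb R}\#\{w\in\mathcal A^n:|\xi_w(y)-\xi|\le\Lambda\gamma_w\}.$$

**Proposition 3.1.** *For every $\Lambda$, $\ \frac1n\log N_n(\Lambda)\to0$.*

*Proof.* Let $\pi(\omega)=(x(\omega),\xi(\omega))$, and let $\Gamma$ be the compact set $\pi(\Sigma)$. On $J\times\mathbb R$ define
$$G_w(x,\xi)=\Big(g_w(x),\ \frac{\xi-\xi_w(x)}{g_w'(x)}\Big).$$
By (2.2), $G_{vw}=G_w\circ G_v$ and $\pi(\sigma^j\omega)=G_{\omega_1\cdots\omega_j}(\pi(\omega))$. Consequently
$$\pi\circ\sigma^j\ \text{ and }\ (\pi,\omega_1,\dots,\omega_j)\ \text{ determine each other.}\tag{3.1}$$
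Let $N_n^0=\max_{\mathbf p}\#\{w\in\mathcal A^n:G_w(\mathbf p)\in\Gamma\}$. This is the largest number of words $\omega_1\cdots\omega_n$ occurring in one fibre of $\pi$.

*Step 1: it suffices to show $\frac1n\log N^0_n\to0$.* Fix $n$. By compactness there is $\eta>0$ such that, for every $\mathbf p$, at most $N_n^0$ words $v\in\mathcal A^n$ satisfy $\operatorname{dist}(G_v(\mathbf p),\Gamma)\le\eta$.

If $|\xi_w(y)-\xi|\le\Lambda\gamma_w$ and $w=vv'$, then $\operatorname{dist}(G_v(y,\xi),\Gamma)\lesssim_\Lambda\gamma_{v'}$. This distance is at most $\eta$ once $|v'|$ exceeds a constant. Choosing $w$ in successive blocks of length $n$ gives $N_m(\Lambda)\le C_{n,\Lambda}(N_n^0)^{m/n}$.

*Step 2: passing to an ergodic measure.* For any probability measure $\mu$ on $\Sigma$, let $\mathcal F(\mu)=H_\mu(\omega_1\mid\pi)$ be the conditional entropy. It is the infimum of $-\int\log p_{\omega_1}(\pi(\omega))\,d\mu$ over continuous maps $p$ from $\Gamma$ to the positive probability vectors. So $\mathcal F$ is concave and upper semicontinuous.

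Suppose $\limsup\frac1n\log N_n^0>0$. Let $\mu^{(n)}$ be uniform on $N_n^0$ points of one fibre of $\pi$ having distinct words $\omega_1\cdots\omega_n$. By the chain rule, (3.1) and concavity,
$$\log N_n^0=\sum_{j=0}^{n-1}\mathcal F(\sigma^j_*\mu^{(n)})\le n\,\mathcal F\Big(\frac1n\sum_{j=0}^{n-1}\sigma^j_*\mu^{(n)}\Big).$$
A suitable weak-* limit is therefore an invariant measure with $\mathcal F>0$. The ergodic component of $\omega$ is almost surely a function of $(\omega_j)_{j\le0}$, hence of $\pi(\omega)$. So $\mathcal F$ is the average of its values on the ergodic components. We obtain an ergodic $\mu$ with $\mathcal F(\mu)>0$. Write $h=h(\mu)$ and $\lambda=\lambda(\mu)$.

*Step 3: a lower bound.* Let $\omega,\omega'$ each have law $\mu$, with $\pi(\omega)=\pi(\omega')$, and be conditionally independent given this common value. Put
$$V^-=\omega_{1-n}\cdots\omega_0,\qquad V=\omega_1\cdots\omega_n,\qquad V'=\omega'_1\cdots\omega'_n.$$
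By (3.1), $H(V'\mid\omega)=H(V\mid\pi)=n\mathcal F(\mu)$. Hence
$$H(V^-,V,V')\ge H(V^-,V)+H(V'\mid\omega)\ge2nh+n\mathcal F(\mu).$$
Since $H(V,V')\le2nh+o(n)$, we get
$$H(V^-\mid V,V')\ge n\mathcal F(\mu)-o(n).\tag{3.2}$$

*Step 4: an upper bound.* By (3.1) and Birkhoff's theorem, $-\frac1n\log\mu(V\mid\pi)\to\mathcal F(\mu)>0$ almost surely. So the conditional measures on the fibres of $\pi$ have no atoms, and $\omega\ne\omega'$ almost surely. By (N) and (2.2), the holomorphic function $D=\xi_{\omega_1\omega_2\cdots}-\xi_{\omega_1'\omega_2'\cdots}$ is then not identically zero. It vanishes at $x=x(\omega)$, so some derivative $D^{(k)}$ has a simple zero at $x$.

Fix a small $\varepsilon>0$. There are $k_*$ and $c_*>0$ such that, for all large $n$, the following hold together with probability at least $1-\varepsilon$:

- $D^{(k)}(x)=0$ and $|D^{(k+1)}(x)|\ge2c_*$ for some $k\le k_*$;
- $\gamma_V,\gamma_{V'}\le e^{-n(\lambda-\varepsilon)}$ and $\gamma_{V^-}\ge e^{-n(\lambda+\varepsilon)}$.

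On this event, (2.3) shows that $D_n=\xi_V-\xi_{V'}$ satisfies $|D_n^{(k)}(x)|\lesssim e^{-n(\lambda-\varepsilon)}$ and $|D_n^{(k+1)}(x)|\ge c_*$. Also $D_n^{(k+2)}$ is uniformly bounded on $I$. So $x$ lies in a union of $O_\varepsilon(1)$ intervals of length $e^{-n(\lambda-\varepsilon)}$ determined by $(V,V')$.

The intervals $g_v(I)$, $v\in\mathcal A^n$, are disjoint, and $g_{V^-}(I)$ contains $x$ and has length $\gtrsim e^{-n(\lambda+\varepsilon)}$. This leaves $O_\varepsilon(e^{2\varepsilon n})$ possibilities for $V^-$. Therefore
$$H(V^-\mid V,V')\le2\varepsilon n+\varepsilon n\log|\mathcal A|+O_\varepsilon(1).$$
For small $\varepsilon$ this contradicts (3.2). ∎

**Corollary 3.2.** *Uniformly in $y\in J$:*

*(a) If $F$ is a family at scale $r$, an interval of length $r$ contains $\xi_w(y)$ for $O(r^{-\varepsilon})$ words $w\in F$.*

*(b) For $r,\rho\in(0,1)$, the intersection of $\Gamma_y$ with an interval of length $r$ is covered by $O(r^{-\varepsilon}\rho^{-\delta})$ intervals of length $r\rho$.*

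*Proof.* Words in $F$ have length $O(1+\log\frac1r)$, so (a) follows from Proposition 3.1. For (b), apply (a) to $\mathcal P(r)$. Then apply (2.5) to each piece $\xi_v(y)+g_v'(y)\Gamma_{g_v(y)}$, $v\in\mathcal P(r)$, that meets the interval. ∎

## 4. Reduction to uncertainty estimates

For a compact set $X\subset\mathbb R$ and a measurable set $Y\subset\mathbb R$, define
$$\Upsilon(X,Y)=\sup\big\{\|f\|_{L^2(Y)}:\ \|f\|_{L^2(\mathbb R)}\le1,\ \operatorname{supp}\hat f\subset X+[-1,1]\big\}\le1.$$

Let $F$ be a family at a small scale $r$. Suppose $0\le\operatorname{Re}s\le1$ and that $\tau=\operatorname{Im}s$ satisfies $0<|\tau|\le r^{-2}$. Put $\mathcal L_{F,s}\Psi=\sum_{a\in F}e^{s\phi_a}\Psi\circ g_a$.

Let $H^2$ be the Hardy space of $\mathbb D_{R_1}$. On $\ell^2(F\times F;H^2)$ define
$$(\mathcal M U)_{b,e}(z)=\sum_{a\in F}e^{s\phi_a(g_b(g_e(z)))}\,U_{a,b}(g_e(z)).$$
If $U[\Psi]_{a,b}=\Psi\circ g_a\circ g_b$, then
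$$\mathcal M\,U[\Psi]=U[\mathcal L_{F,s}\Psi].\tag{4.1}$$
For $A,B\subset F$, define $\mathcal M_{A,B}$ by restricting the sum to $a\in A$ and setting the components with $e\notin B$ to zero. Finally put
$$t_{b,e}=\frac\tau{2\pi}\big(g_b(y_e)-y_b\big),\qquad X_{B,b}=\{t_{b,e}:e\in B\},\qquad Y_{A,b}=\{\xi_a(y_b):a\in A\}+[-r,r].$$
The set $X_{B,b}$ is $\nu_0$-porous and lies in $[-C/r,C/r]$.

**Proposition 4.1.**
$$\|\mathcal M_{A,B}\|\lesssim r^{\operatorname{Re}s-\frac12-\varepsilon}\,(|\tau|r^2)^{-1/2}\max_{b\in F}\Upsilon(X_{B,b},Y_{A,b}).$$

*Proof.* Fix $b$, and fix $z$ with $|z|=R_1$. Put
$$\zeta_e=g_b(g_e(z))-y_b,\qquad \theta_e=\tau\big(g_b(g_e(z))-g_b(y_e)\big).$$
Then $|\zeta_e|\le C_1r$, $|\theta_e|\le C_1$, and $\tau\zeta_e=2\pi t_{b,e}+\theta_e$. By Taylor's formula,
$$s\phi_a(y_b+\zeta)=s\phi_a(y_b)+i\tau\xi_a(y_b)\zeta+\varrho_a(\zeta),$$
where $\varrho_a$ is holomorphic and $O(1)$ on $|\zeta|\le2C_1r$. So for $e\in B$,
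$$(\mathcal M_{A,B}U)_{b,e}(z)=\sum_{a\in A}e^{2\pi i\,\xi_a(y_b)t_{b,e}}\ \Phi_a(\zeta_e,\theta_e,g_e(z)),$$
where
$$\Phi_a(\zeta,\theta,z')=e^{s\phi_a(y_b)+\varrho_a(\zeta)+i\xi_a(y_b)\theta}\,U_{a,b}(z').$$

The function $\Phi_a$ is holomorphic and $O(r^{\operatorname{Re}s}\|U_{a,b}\|)$ on the polydisc with radii $2C_1r$, $2C_1$, $\frac12(R_0+R_1)$. It is evaluated in the polydisc with radii $C_1r$, $C_1$, $R_0$. Its Taylor series therefore separates $a$ from $e$, with geometrically decaying terms. Hence
$$\sum_{e}|(\mathcal M_{A,B}U)_{b,e}(z)|^2\lesssim r^{2\operatorname{Re}s}\|\mathcal E_b\|^2\sum_a\|U_{a,b}\|^2,\qquad \mathcal E_b=\big(e^{2\pi i\xi_a(y_b)t_{b,e}}\big)_{e\in B,\,a\in A}.$$
Integrating in $z$ and summing in $b$ gives $\|\mathcal M_{A,B}\|\lesssim r^{\operatorname{Re}s}\max_b\|\mathcal E_b\|$.

We bound the transpose of $\mathcal E_b$ by the usual large sieve argument. Fix a Schwartz function $\psi$ with $\operatorname{supp}\hat\psi\subset[-1,1]$ and $|\psi|\ge1$ on an interval containing all values $\xi_w(y)$, $y\in J$. For a unit vector $\mathbf v\in\ell^2(B)$ let
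$$f(\xi)=\psi(\xi)\sum_{e\in B}\mathbf v_e\,e^{2\pi it_{b,e}\xi}.$$
By (2.4), a unit interval contains $t_{b,e}$ for $O((|\tau|r^2)^{-1})$ indices $e$. Thus $\|f\|_2^2+r^2\|f'\|_2^2\lesssim(|\tau|r^2)^{-1}$. The Sobolev inequality on intervals of length $2r$ and Corollary 3.2(a) give
$$\sum_{a\in A}|f(\xi_a(y_b))|^2\lesssim r^{-1-\varepsilon}\int_{Y_{A,b}}\big(|f|^2+r^2|f'|^2\big).$$
Both $f$ and $f'$ have Fourier support in $X_{B,b}+[-1,1]$, and the result follows. ∎

As in [DZw, Fu], repeated substitution shows that $\mathcal L_s\Psi=\Psi$ implies $\mathcal L_{\mathcal P(r),s}\Psi=\Psi$. With $r=|\tau|^{-1/2}$, the trivial bound $\Upsilon\le1$ therefore already proves Fu's conjecture for all $c<-2$. The rest of the paper gains a power of $r$.

## 5. Two uncertainty principles

We quote the following results.

**Theorem A** (a special case of Shmerkin [S, Theorem 2.1]). *Given $\varepsilon>0$ and $D_0$, there are an integer $D\ge D_0$ and $\eta>0$ such that the following holds for all large multiples $m$ of $D$. Let $\mu$ be a probability measure on $2^{-m}\mathbb Z\cap[0,\frac12)$ with $\|\mu*\mu\|_{\ell^2}\ge2^{-\eta m}\|\mu\|_{\ell^2}$. Then either $\mu$ has an atom of mass at least $2^{-\varepsilon m}$, or there is an interval of length $2^{-jD}$, with $j$ an integer and $0\le j<m/D$, such that $\operatorname{supp}\mu$ meets at least $2^{(1-\varepsilon)D}$ of its $2^D$ equal subintervals.*

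**Theorem B** (Bourgain–Dyatlov [BD, Lemma 3.1]; for porous sets, Cohen [C, Proposition 1.7]). *Given $\nu,\ell_*\in(0,1)$ and $L_0>1$, there is $c_*>0$ with the following property. Let $\mathcal S\subset\mathbb R$ be bounded and satisfy the $\nu$-porosity condition for all intervals of length at least $L_0$. Then there is $\psi\in L^2$, supported in $[-\ell_*,\ell_*]$, with*
$$\|\hat\psi\|_{L^2[-1,1]}\ge c_*,\qquad|\hat\psi(t)|\le(1+t^2)^{-1/2}\ \text{ on }\mathbb R,\qquad|\hat\psi(t)|\le e^{-c_*|t|/\log(2+|t|)}\ \text{ on }\mathcal S.$$

### Sets of dimension at most about 1/2

The use of an $L^4$ norm here goes back to Dyatlov and Zahl [DZa].

**Proposition 5.1.** *There is $\varepsilon_0>0$, depending only on $\nu_0$, with the following property. If $X\subset[-C/r,C/r]$ is $\nu_0$-porous, $\#X\le r^{-1/2-\varepsilon_0}$, and $|Y|\le2r^{1/2-\varepsilon_0}$, then $\Upsilon(X,Y)\lesssim r^{\varepsilon_0}$.*

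*Proof.* Let $\|f\|_2=1$ and $\operatorname{supp}\hat f\subset X+[-1,1]$. Put $\varphi(n)=\|\hat f\|_{L^2[n,n+1]}$ for $n\in\mathbb Z$. Then $\|\varphi\|_2=1$, $\|\varphi\|_1\lesssim r^{-1/4-\varepsilon_0/2}$, and
$$\|f\|_{L^2(Y)}^2\le|Y|^{1/2}\|\hat f*\hat f\|_2\lesssim r^{1/4-\varepsilon_0/2}\|\varphi*\varphi\|_2.$$

By porosity there is $\delta'=\delta'(\nu_0)<1$ such that, for all $D$ and any interval of length at least $2^D$, the set $X+[-2,2]$ meets $O(2^{\delta'D})$ of its $2^D$ equal subintervals. Apply Theorem A to $\varphi/\|\varphi\|_1$, translated and rescaled, with $2^m\asymp1/r$, with $\varepsilon<\min(\frac18,1-\delta')$, and with $D_0$ large. The second alternative of Theorem A is then impossible. We may assume $\eta\le\frac18$. So either
$$\|\varphi*\varphi\|_2\lesssim r^\eta\|\varphi\|_1,\qquad\text{or}\qquad\|\varphi*\varphi\|_2\le\|\varphi\|_1\lesssim r^{-1/8}\|\varphi\|_\infty\le r^{-1/8}.$$
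In both cases $\|f\|^2_{L^2(Y)}\lesssim r^{\eta-\varepsilon_0}$. Take $\varepsilon_0=\eta/3$. ∎

### Sets with holes at a positive proportion of scales

We follow the scheme of [BD] with two changes. The unique continuation estimate is localized to a single hole, and the iteration uses multipliers that exceed $1$ near the holes.

**Lemma 5.2.** *Given $\nu,\varepsilon\in(0,1)$ there is $C$ with the following property. If $X$ is compact and $\nu$-porous, $f\in L^2$ has $\operatorname{supp}\hat f\subset X+[-5,5]$, and $H\subset[-3,3]$ is an interval of length $\nu$, then*
$$\int_{-3}^3|f|^2\le C\int_H|f|^2+\varepsilon\|f\|_2^2.$$

*Proof.* Implied constants here depend only on $\nu$. For $\eta\in\mathbb R$, apply Theorem B to $X-\eta+[-6,6]$ with $\ell_*=\nu/3$. Choose $t_0\in[-1,1]$ with $|\hat\psi(t_0)|\ge c_*/2$, and define $\hat\psi_\eta(t)=\hat\psi(t-\eta+t_0)$. Put $\Theta(t)=c'|t|/\log(2+|t|)$, with $c'=c'(\nu)>0$ small. Then $\psi_\eta$ is supported in $[-\nu/3,\nu/3]$, and
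$$|\hat\psi_\eta(\eta)|\gtrsim1,\qquad|\hat\psi_\eta(t)|\lesssim(1+|t-\eta|)^{-1},\qquad|\hat\psi_\eta(t)|\lesssim e^{-2\Theta(t-\eta)}\ \text{ on }\operatorname{supp}\hat f.$$
By Bernstein's inequality the $\hat\psi_\eta$ are uniformly Lipschitz. Let $\eta$ run over a sufficiently fine lattice depending on $\nu$. Then $\sum_\eta|\hat\psi_\eta|^2\asymp1$, so
$$\sum_\eta\|\psi_\eta*g\|_2^2\asymp\|g\|_2^2\qquad(g\in L^2).\tag{5.1}$$

Put $f_\eta=e^{-2\pi i\eta\xi}(\psi_\eta*f)$ and $\|G\|_*=\|e^{\Theta}\hat G\|_2$. Let $H'$ be the middle third of $H$. The decay on $\operatorname{supp}\hat f$, and (5.1) applied to $f1_H$, give respectively
$$\sum_\eta\|f_\eta\|_*^2\lesssim\|f\|_2^2,\qquad\sum_\eta\|f_\eta\|^2_{L^2(H')}\lesssim\|f\|^2_{L^2(H)}.\tag{5.2}$$

For large $L$, choose $L'\in[L/2,L]$ such that the integral of $|f|^2$ over $\{L'-2\le|\xi|\le L'\}$ is $O(\|f\|_2^2/L)$. Let $g=f1_{[-L',L']}$. On $|\xi|\le L'-1$ we have $\psi_\eta*g=\psi_\eta*f$. Elsewhere $\psi_\eta*g=\psi_\eta*(f1_{\{L'-2\le|\xi|\le L'\}})$. Two applications of (5.1) yield
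$$\int_{-3}^3|f|^2\lesssim\sum_\eta\|f_\eta\|_{L^2[-L,L]}^2+L^{-1}\|f\|_2^2.\tag{5.3}$$

We claim there is $C'=C'(\nu,L)$ such that, for all $G$,
$$\|G\|^2_{L^2[-L,L]}\le C'\|G\|^2_{L^2(H')}+L^{-1}\|G\|_*^2.\tag{5.4}$$
Indeed, $\|G\|_*\le1$ implies $\|G^{(k)}\|_\infty\le C^{k+1}(k\log(k+2))^k$ for all $k$. If (5.4) failed, the Arzelà–Ascoli theorem would produce a nonzero function that obeys these bounds and vanishes on an interval. This contradicts the Denjoy–Carleman theorem, since $\sum_{k\ge2}1/(k\log k)=\infty$.

Combine (5.2)–(5.4) and take $L$ large. ∎

Say that $Y$ has a *$\nu$-hole at $(\xi,k)$* if $[\xi-2^{-k},\xi+2^{-k}]$ contains an interval of length $\nu2^{-k}$ disjoint from $Y$.

**Proposition 5.3.** *Given $\nu,p\in(0,1)$ there are $C,\beta_1>0$ with the following property. Let $X$ be compact and $\nu$-porous, and let $T\in\mathbb N$. Suppose that for every $\xi\in Y$, the set $Y$ has a $\nu$-hole at $(\xi,k)$ for at least $pT$ integers $k\in[1,T]$. Then $\Upsilon(X,Y)\le C2^{-\beta_1T}$.*

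*Proof.* *One scale.* We construct $\theta>0$ and $k_0\in\mathbb N$, depending only on $\nu,p$, with the following property. Let $Y$ be any set, and let $Y^*$ be the set of $\xi\in Y$ such that $Y$ has a $\nu$-hole at $(\xi,0)$. Then there is a bounded function $\mathfrak m$, with Fourier support in $[-2^{k_0},2^{k_0}]$, such that
$$|\mathfrak m|^2\ge e^{\theta1_{Y^*}-\theta p/4}\ \text{ on }Y,\qquad\|\mathfrak mf\|_2^2\le e^{\theta p/4}\|f\|_2^2.\tag{5.5}$$
The second bound holds whenever $\operatorname{supp}\hat f\subset X'+[-4,4]$ for some compact $\nu$-porous $X'$.

For each integer $n$ such that $[n,n+1]$ meets $Y^*$, choose an interval of length $\nu$ in $[n-1,n+2]\setminus Y$. Let $\mathcal H$ be the union of the middle thirds of these intervals, and let $\mathcal N$ be the union of the corresponding intervals $[n-3,n+3]$.

Fix a Schwartz function $\psi$ with $\operatorname{supp}\hat\psi\subset[-1,1]$ and $|\psi|\ge1$ on $[-3,3]$. Apply Lemma 5.2, with $\nu/3$ and a small $\varepsilon$, to the functions $\psi\cdot f(\cdot+n)$, and sum over these $n$. This gives $C_1=C_1(\nu,p)\ge1$ with
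$$\int_{\mathcal N}|f|^2\le C_1\int_{\mathcal H}|f|^2+\frac p{20}\|f\|_2^2.$$

Choose $(3/\nu)$-Lipschitz functions $\chi_1,\chi_2:\mathbb R\to[0,1]$ such that $\chi_1=1$ on $Y^*$, $\chi_1=0$ off $\mathcal N$, $\chi_2=1$ on $\mathcal H$, and $\chi_2=0$ on $Y$. Put
$$\mathfrak m_0=\Big(1+\frac{\chi_1-C_1\chi_2}{2C_1}\Big)^{1/2},\qquad e^\theta=1+\frac1{2C_1}.$$
Then $\mathfrak m_0^2\ge e^{\theta1_{Y^*}}$ on $Y$, and
$$\|\mathfrak m_0f\|_2^2\le\Big(1+\frac p{40C_1}\Big)\|f\|_2^2\le e^{\theta p/10}\|f\|_2^2.$$
The function $\mathfrak m_0$ is $O(1/\nu)$-Lipschitz and lies between $\frac12$ and $2$. Let $\mathfrak m$ be its convolution with a Schwartz approximate identity with Fourier support in $[-2^{k_0},2^{k_0}]$. For large $k_0=k_0(\nu,p)$ we have $e^{-\theta p/10}\le|\mathfrak m/\mathfrak m_0|^2\le e^{\theta p/10}$, and (5.5) follows.

*Iteration.* Let $\operatorname{supp}\hat f\subset X+[-1,1]$. For $1\le k\le T$ let $\mathfrak m_k(\xi)=\mathfrak m(2^k\xi)$, where $\mathfrak m$ is constructed for the set $2^kY$. For each residue class $i$ modulo $k_0$ let $\Pi_i=\prod_{k\equiv i}\mathfrak m_k$. This product has at most $T/k_0+1$ factors.

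The product of $f$ with the factors of $\Pi_i$ that precede $\mathfrak m_k$ has Fourier support in $X+[-4\cdot2^k,4\cdot2^k]$. Since $2^{-k}X$ is $\nu$-porous, (5.5) applies at each step after rescaling. So
$$\|\Pi_if\|_2^2\le e^{\theta p(T/k_0+1)/4}\|f\|_2^2.$$
For each $\xi\in Y$, some class $i$ contains at least $pT/k_0$ of the scales at which $\xi$ has a hole. For that class,
$$|\Pi_i(\xi)|^2\ge e^{\theta pT/k_0-\theta p(T/k_0+1)/4}.$$
Integrating $\sum_i|\Pi_if|^2$ over $Y$ gives $\int_Y|f|^2\le k_0e^{\theta p/2}e^{-\theta pT/(2k_0)}\|f\|_2^2$. ∎

## 6. Typical orbits stay away from the overlaps

The aim of this section is the following.

**Proposition 6.1.** *Let $\mu$ be ergodic with $\dim\mu>\frac12$. For $\mu$-almost every $\omega$ we have $\Delta(\sigma^{-m}\omega)>e^{-\lambda_0m}$ for all sufficiently large $m$.*

We first study words made of independent blocks. Fix $t>\frac12$. Let $q$ be small, and let $A\subset W(q)$ satisfy $|A|\ge q^{-t}$. We view $A^n$ as the list of concatenations of $n$ blocks from $A$, with the uniform probability. A word has $O_n(1)$ such decompositions, so $A^n$ is a family at scale $q^n$. Constants below may depend on $t$ and on the number of blocks, but not on $q$ or $A$.

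Let $a\in A^n$ be random, let $x\in J$, and let $I'$ be an interval of length $q^i$, where $0\le i\le n$. Apply (2.4) to the last $i$ blocks of $a$, and Corollary 3.2(a) to the first $i$ blocks. This gives
$$\Pr(y_a\in I')\lesssim q^{it},\qquad\Pr(\xi_a(x)\in I')\lesssim q^{i(t-\varepsilon)}.\tag{6.1}$$
Hence, for every interval $I'$ with $|I'|\ge q^n$,
$$\Pr(y_a\in I')+\Pr(\xi_a(x)\in I')\lesssim q^{-1/2}|I'|^{1/2}.\tag{6.2}$$

**Lemma 6.2.** *There is an integer $k=k(t)$ such that the following holds for every $\ell\ge1$. For random $u\in A^{k\ell}$, every word $v$, every $x\in J$, and every interval $I'$ with $|I'|\ge q^\ell$,*
$$\Pr\big(\phi_{uv}(x)\in I'\big)\lesssim_\ell q^{-k}|I'|.$$

*Proof.* Let $k'=\lceil10/(t-\frac12)\rceil$ and $k=k'+2$. For $1<|\tau|\le q^{-\ell}$, let $i$ be the least integer with $|\tau|\le q^{-2i}$. Then $1\le i\le\ell$. Put $r=q^i$ and $F=A^i$, so that $q^2\le|\tau|r^2\le1$ and $|F|\ge r^{-t}$. Proposition 4.1, with $\operatorname{Re}s=0$ and $\operatorname{Im}s=\tau$, gives
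$$|F|^{-1}\|\mathcal M\|\lesssim q^{-1}r^{(t-1/2)/2}.$$

Let $\Psi=e^{s\phi_v}$. It is $O(1)$ within distance $O(r^2)$ of $I$, so $\|U[\Psi]\|\lesssim|F|\lesssim r^{-1}$. By (4.1), for $b,e\in F$ and $x'\in J$,
$$|F|^{-k'}\big|(\mathcal L_{F,s}^{k'}\Psi)(g_b(g_e(x')))\big|\lesssim q^{-k'}r^{5}r^{-1}\le q^{-k}|\tau|^{-2}.$$
Now $\mathbb E\,e^{s\phi_{uv}(x)}=|A|^{-k\ell}\mathcal L_{A,s}^{k\ell}\Psi(x)$, and $k\ell-k'i\ge2i$. So this expectation is an average of the quantities just bounded, multiplied by numbers of modulus one. The characteristic function of $\phi_{uv}(x)$ is therefore $O(q^{-k}|\tau|^{-2})$ for $1<|\tau|\le q^{-\ell}$.

By Esseen's concentration inequality, the probability of $I'$ is at most $C|I'|$ times the integral of the modulus of the characteristic function over $|\tau|\le1/|I'|$. The lemma follows. ∎

It matters below that the loss $q^{-k}$ does not depend on $\ell$.

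**Lemma 6.3.** *There is an integer $K=K(t)$ such that the following holds for every $\Lambda\ge1$. Call $(u,w)\in A^K\times A^K$ bad if there is an infinite word $\alpha$, whose first letter differs from that of $w$, with*
$$|\xi_w(y_u)-\xi_\alpha(y_u)|\le\Lambda q^K.$$
*Then a uniformly random pair is bad with probability $O_\Lambda(q^{1/2})$.*

*Proof.* For infinite words $\alpha',\alpha$ with different first letters, put $D=\xi_{\alpha'}-\xi_\alpha$ and
$$E=S_{\alpha'}-S_\alpha=D'-\tfrac12(\xi_{\alpha'}+\xi_\alpha)D.\tag{6.3}$$
If $D(x)=0$ and all derivatives of $E$ vanish at $x$, then $E\equiv0$, and the linear equation (6.3) forces $D\equiv0$. This contradicts (N). By compactness there are $k_1\ge1$ and $c_1>0$ such that, for all such words and all $x\in J$,
$$|D(x)|+\sum_{i=0}^{k_1}|E^{(i)}(x)|\ge c_1.\tag{6.4}$$

Let $k$ be as in Lemma 6.2. Put $\ell_0=4^{k_1}$, choose an integer $\ell$ with $(1-\delta)\ell\ge k+\ell_0+4$, and put $K=(k+3)\ell$.

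Let $(u,w)$ be bad, with witness $\alpha$. From now on $x=y_u$, $D=\xi_w-\xi_\alpha$ and $E=S_w-S_\alpha$. Identity (6.3) holds with $w$ in place of $\alpha'$. For small $q$, so does (6.4), with $c_1/2$ in place of $c_1$. We bound separately the probability that there is a witness of each of the following two kinds.

**Case 1: $|E(x)|\le q^{\ell_0}$.** By (6.4), the inequalities $|E^{(i)}(x)|\le q^{4^{k_1-i}}$ cannot all hold for $0\le i\le k_1$. So there is $i<k_1$ such that, with $n=4^{k_1-i-1}$ and $\theta=q^n$,
$$|E^{(i)}(x)|\le\theta^4,\qquad|E^{(i+1)}(x)|>\theta.$$

Fix $i$. Condition on $w$ and on the word $\tilde u$ formed by the last $2n$ blocks of $u$. Then $x$ lies in $g_{\tilde u}(I)$, which has length $O(\theta^2)$. The prefix $v\in\mathcal P(\theta^2)$ of $\alpha$ satisfies $|\xi_v(y_{\tilde u})-\xi_w(y_{\tilde u})|\lesssim\theta^2$. By Corollary 3.2(a), there are $O(\theta^{-\varepsilon})$ possible words $v$.

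By (2.3), $S_w-S_v$ differs from $E$ by $O(\theta^4)$ in $C^{k_1}(I)$. So its derivative of order $i+1$ has modulus at least $\theta/2$ throughout $g_{\tilde u}(I)$, while its derivative of order $i$ is $O(\theta^4)$ at $x$. For each possible $v$, this confines $x$ to an interval of length $O(\theta^3)$.

Pull this interval back by $g_{\tilde u}$ and apply (6.1) to the remaining blocks of $u$. The probability is $O(\theta^t)$. Case 1 therefore has probability $O(q^{t-\varepsilon})=O(q^{1/2})$.

**Case 2: $|E(x)|>q^{\ell_0}$.** By (6.3), $|D'(x)|\ge\frac12q^{\ell_0}$. Put $\rho=q^\ell$ and $r=q^{K-\ell}\le\rho$. Split
$$u=u_0u_1u_2u_3,\quad w=w'w'',\qquad u_0,u_1,u_3,w''\in A^\ell,\quad u_2\in A^{k\ell},\quad w'\in A^{K-\ell}.$$
Let $\bar x=y_{u_1u_2u_3}$ and $\hat x=y_{u_3}$. Then $|x-\bar x|\lesssim r$ and $|x-\hat x|\lesssim\rho$.

The prefix $v\in\mathcal P(\rho)$ of $\alpha$ satisfies $|\xi_v(\hat x)-\xi_{w'}(\hat x)|\lesssim\rho$. Moreover the number $d_v=\xi'_{w'}(\hat x)-\xi'_v(\hat x)$ equals $D'(x)+O(\rho)$, so $q^{\ell_0}\lesssim|d_v|\lesssim1$. Condition on $u_1,u_3,w'$. By Corollary 3.2(a), there are $O(\rho^{-\varepsilon})$ words $v$ with these properties. Fix one, and define
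$$P=r^{-1}g'_{w'}(\hat x)\,\xi_{w''}(g_{w'}(\hat x)),\qquad Q=\rho^{-1}\big(g_{u_1}(y_{u_0})-y_{u_1}\big),\qquad\kappa=d_v\,\rho r^{-1}g'_{u_2u_3}(y_{u_1}).$$
These are functions of $w''$, $u_0$ and $u_2$ respectively, so they are independent. They satisfy $|P|,|Q|\lesssim1$ and $q^{\ell_0}\lesssim|\kappa|\lesssim1$.

By (2.2), (2.3) and Taylor's formula,
$$\xi_w(\bar x)=\xi_{w'}(\bar x)+rP+O(r\rho),\qquad D(x)-D(\bar x)=r\kappa Q+O(r\rho).$$
Since $D(x)=O(r\rho)$, it follows that
$$\xi_{w'}(\bar x)+r(P+\kappa Q)=\xi_\alpha(\bar x)+O(r\rho).$$
Apply Corollary 3.2(b) to $\Gamma_{\bar x}$. It shows that $P+\kappa Q$ lies in a set $\mathcal Z$ which is a union of $O(r^{-\varepsilon}\rho^{-\delta})$ disjoint intervals of length $\rho$. Among the remaining random variables, $\mathcal Z$ depends only on $u_2$.

We now argue as in Kaufman's proof of the projection theorem [K]. Let $P',Q'$ be independent copies of $P,Q$. Apply Cauchy–Schwarz for fixed $u_2$, and then average over $u_2$:
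$$\Pr(P+\kappa Q\in\mathcal Z)^2\lesssim r^{-\varepsilon}\rho^{-\delta}\,\Pr\big(|P-P'+\kappa(Q-Q')|\le\rho\big).\tag{6.5}$$
By (6.2), for every $L\ge\rho$,
$$\Pr\big(|P-P'|\lesssim L,\ |Q-Q'|\lesssim L\big)\lesssim q^{-1}L.$$

On the event on the right of (6.5) we have $|P-P'|\lesssim\rho+|Q-Q'|$. So the part of that event where $|Q-Q'|\le\rho$ has probability $O(q^{-1}\rho)$.

Next fix $P,P',Q,Q'$ with $L<|Q-Q'|\le2L$, where $\rho\le L\lesssim1$. The event confines $\kappa$ to an interval of length $2\rho/L$. It therefore confines $\log|\kappa|$ to an interval of length $O(q^{-\ell_0}\rho/L)$. Since $\log|\kappa|$ is a constant plus $\phi_{u_2u_3}(y_{u_1})$, Lemma 6.2 bounds the conditional probability by $O(q^{-k-\ell_0}\rho/L)$.

Sum over the $O(\log\frac1q)$ dyadic values of $L$. The probability on the right of (6.5) is $O(q^{-k-\ell_0-2}\rho)$. After summing over $v$, Case 2 has probability
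$$\lesssim\rho^{-\varepsilon}\big(r^{-\varepsilon}q^{-k-\ell_0-2}\rho^{1-\delta}\big)^{1/2}\le\rho^{-\varepsilon}r^{-\varepsilon/2}q.$$
This is $O(q^{1/2})$ for small $\varepsilon$. ∎

*Proof of Proposition 6.1.* Write $d=\dim\mu$. Fix $t\in(\frac12,d)$, let $K=K(t)$, and fix $0<\varepsilon<\min(d-t,\frac1{8K})$. Let $\mathcal O$ be given by Lemma 2.1. For large $m$ put
$$q=e^{-\lambda_0m/K},\qquad A=\{a\in W(q):\mu_a\in\mathcal O\},$$
so that $|A|\le q^{-d-\varepsilon}$.

Starting between the positions $-m$ and $-m+1$ of $\omega$, cut $K$ consecutive blocks to the left and $K$ to the right. End each block as soon as its $\gamma$ is at most $q$. Let $u$ and $w$ be the resulting words on the left and right. Every block lies in $W(q)$, has length $\asymp m$, and occupies positions in $[-Cm,Cm]$.

For $\varphi\in L^1(\mu)$, Birkhoff's theorem for $\sigma$ and $\sigma^{-1}$ gives, almost surely,
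$$\sum_{i\le j<i'}\varphi(\sigma^j\omega)=(i'-i)\int\varphi\,d\mu+o(m)\qquad\text{uniformly for }|i|,|i'|\le Cm.$$
Apply this to indicators of cylinders, to $\log|g'_{\omega_1}(x(\omega))|$, and to $-\log\mu(\omega_1\mid\omega_0,\omega_{-1},\dots)$. It follows that, almost surely, for all large $m$:

1. all $2K$ blocks belong to $A$;
2. the conditional probability of the string $uw$ at its position, given all symbols to its left, is at most $q^{2K(d-\varepsilon)}$.

If moreover $\Delta(\sigma^{-m}\omega)\le e^{-\lambda_0m}=q^K$, then $(u,w)$ is bad for a constant $\Lambda=\Lambda(K)$, by (2.1) and (2.3).

The number of bad pairs in $A^K\times A^K$ is $O(q^{-2Kt}+q^{1/2-2K(d+\varepsilon)})$. This is trivial if $|A|<q^{-t}$, and follows from Lemma 6.3 otherwise. For each given pair, the set of $\omega$ that produce this pair and satisfy condition 2 has measure at most $q^{2K(d-\varepsilon)}$. The total measure is therefore
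$$O\big(q^{2K(d-t-\varepsilon)}+q^{1/2-4K\varepsilon}\big).$$
This is summable in $m$, and the Borel–Cantelli lemma finishes the proof. ∎

## 7. Proof of Theorem 2

**Lemma 7.1.** *Let $\mu$ be invariant with $\dim\mu>\frac12$. There are a neighbourhood $\mathcal O$ of $\mu$ and $\beta_\mu>0$ such that, uniformly over small $r$, points $y\in J$, and compact $\nu_0$-porous sets $X$,*
$$\Upsilon(X,Y)\lesssim r^{\beta_\mu},\qquad\text{where }Y=\{\xi_a(y):a\in W(r),\ \mu_a\in\mathcal O\}+[-r,r].$$

*Proof.* *The neighbourhood.* The quantity $h-\lambda/2$ is the average of its values on ergodic components. So the components of dimension greater than $\frac12$ have positive total mass. By Proposition 6.1 there are $M_0$ and $p_0>0$ such that, for every $M\ge M_0$, the open set
$$\{\omega:\ \Delta(\sigma^{-m}\omega)>e^{-\lambda_0m}\ \text{ for all }M_0\le m\le M\}$$
has $\mu$-measure greater than $p_0$. The integer $M$ will be chosen last. Take a clopen subset $\mathcal G$ of this set with $\mu(\mathcal G)>p_0$, and let $\mathcal O=\{\mu':\mu'(\mathcal G)>p_0\}$.

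Fix a letter $\ast\in\mathcal A$. To each $a\in W(r)$ with $\mu_a\in\mathcal O$ attach the sequence $\omega$ with $x(\omega)=y$ and $\omega_1\omega_2\cdots=a\ast\ast\ast\cdots$. By (2.3), $Y$ lies in the union of the intervals $\xi(\omega)+[-C_2r,C_2r]$, where $C_2$ depends only on the system. Since $\mathcal G$ depends on finitely many coordinates, $\sigma^j\omega\in\mathcal G$ for at least $p_0|a|-O_M(1)$ indices $j\in[M,|a|]$.

*Colouring.* Fix $\Lambda$ such that $|\xi_{e\alpha}-\xi_e|\le(\Lambda-1)\gamma_e$ on $I$ for all words $e,\alpha$. For each word $v$, consider the intervals
$$\{\xi:|\xi-\xi_e(g_v(y))|\le\Lambda\gamma_e\},\qquad e\in\mathcal A^M.$$
No point lies in more than $N_M(\Lambda)$ of them. Colouring greedily from left to right, we can use $N_M(\Lambda)$ colours so that intervals of the same colour are disjoint. Fix such a colouring for each $v$.

Cut $\omega_1\omega_2\cdots$ into blocks of length $M$. Give each block $e$ the colour it has for the word $v$ formed by the preceding blocks. The *class* of $\omega$ is the list of colours of its first $\lceil n_r/M\rceil$ blocks, where $n_r\le C\log\frac1r$ is the maximal length of a word in $W(r)$. The number of classes is at most
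$$N_M(\Lambda)^{1+C\log(1/r)/M}.\tag{7.1}$$
If distinct sequences $\omega,\omega'$ of the same class first differ in the block ending at index $n$, then (2.2) and the choice of $\Lambda$ give
$$|\xi(\omega)-\xi(\omega')|\gtrsim\gamma_{\omega_1\cdots\omega_n},\tag{7.2}$$
with a constant independent of $M$.

*Holes.* Fix a class, and let $Y'$ be the union of the intervals $\xi(\omega)+[-C_2r,C_2r]$ over this class. Take $\omega$ in the class and $j\ge M$ with $\sigma^j\omega\in\mathcal G$. Write $\gamma=\gamma_{\omega_1\cdots\omega_j}$.

Suppose that $\omega'$ in the class first differs from $\omega$ at index $i+1$, where $m=j-i>M_0$.

- If $m\le M$, then (2.6) and (2.1) give $|\xi(\omega)-\xi(\omega')|\gtrsim\gamma_{\omega_1\cdots\omega_i}e^{-\lambda_0m}\gtrsim\gamma$.
- If $m>M$, then the block containing $i+1$ ends before $j$, and (7.2) gives the same bound.

Thus $|\xi(\omega)-\xi(\omega')|\ge c_2\gamma$, where $c_2\in(0,1)$ depends only on the system.

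All other $\omega'$ in the class share the prefix $v=\omega_1\cdots\omega_{j-M_0}$. For these, $\xi(\omega')\in\xi_v(y)+g_v'(y)\Gamma_{g_v(y)}$. By (2.5), the $\nu\gamma$-neighbourhood of this set has measure $O_{M_0}(\nu^{1-\delta}\gamma)$. Fix $\nu<c_2/4$, depending only on $M_0$ and the system, such that this measure is less than $c_2\gamma$.

Then some point within $c_2\gamma/2$ of $\xi(\omega)$ is at distance at least $\nu\gamma$ from $\xi(\omega')$ for every $\omega'$ in the class. If $\nu\gamma\ge4C_2r$, the interval of length $\nu\gamma$ centred at that point misses $Y'$. It also lies within distance $\gamma$ of each $\xi\in\xi(\omega)+[-C_2r,C_2r]$. So $Y'$ has a $\nu/2$-hole at $(\xi,k)$, where $2^{-k-1}<\gamma\le2^{-k}$.

Put $T=\lceil\log_2\frac1r\rceil$. The conditions $\nu\gamma\ge4C_2r$ and $1\le k\le T$ exclude only boundedly many $j\le|a|$. By (2.1), $|a|\gtrsim T$ and each $k$ arises from $O(1)$ values of $j$, with constants depending only on the system. Hence, once $r$ is small in terms of $M$, every point of $Y'$ has $\nu/2$-holes at no fewer than $pT$ scales in $[1,T]$. Here **$p>0$ and $\nu$ do not depend on $M$**.

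Proposition 5.3 now gives $\Upsilon(X,Y')\lesssim r^{\beta_1}$, with $\beta_1>0$ independent of $M$. By Proposition 3.1 we can choose $M$ so large that (7.1) is $O(r^{-\beta_1})$. Summing over the classes gives $\Upsilon(X,Y)^2\lesssim r^{\beta_1}$. ∎

*Proof of Theorem 2.* Let $\varepsilon_0$ be as in Proposition 5.1. Give each invariant measure $\mu$ an open neighbourhood as follows.

- If $\dim\mu\le\frac12$, use Lemma 2.1 with $\varepsilon=\varepsilon_0/2$.
- If $\dim\mu>\frac12$, use Lemma 7.1.

The space of invariant probability measures is compact, so finitely many of these neighbourhoods cover it. Fix such a cover.

Suppose $\mathcal L_s\Psi=\Psi$, with $\Psi\ne0$, $\operatorname{Re}s\ge0$, and $|\operatorname{Im}s|$ large. By (2.8), $\operatorname{Re}s\le1$. Put $r=|\operatorname{Im}s|^{-1/2}$ and $F=\mathcal P(r)$. By (4.1), $U[\Psi]$ is a nonzero fixed vector of $\mathcal M$. Hence $\|\mathcal M^3\|\ge1$.

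Let $F_0$ consist of the words $a\in F$ for which $\mu_a$ lies in a neighbourhood of the first kind in our cover. Let $F_1=F\setminus F_0$. For small $r$ we have $|F_0|\le r^{-1/2-\varepsilon_0}$. Write
$$\mathcal M=\mathcal M_{F_1,F}+\mathcal M_{F_0,F_0}+\mathcal M_{F_0,F_1}.$$
Apply Proposition 4.1 to each term. Use Lemma 7.1 for the first term, Proposition 5.1 for the second, and $\Upsilon\le1$ for the third. There is $\beta_0\in(0,1)$, depending only on the system, such that
$$\|\mathcal M_{F_1,F}\|+\|\mathcal M_{F_0,F_0}\|\lesssim r^{\operatorname{Re}s-\frac12-\varepsilon+\beta_0},\qquad\|\mathcal M_{F_0,F_1}\|\lesssim r^{\operatorname{Re}s-\frac12-\varepsilon}.$$

The third term satisfies $(\mathcal M_{F_0,F_1})^3=0$. Indeed, three applications move the indices along a chain
$$(a,b)\to(b,e)\to(e,e')\to(e',e'').$$
The first step requires $e\in F_1$, and the third requires $e\in F_0$.

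So every nonzero term in the expansion of $\mathcal M^3$ contains one of the first two operators, and
$$1\le\|\mathcal M^3\|\lesssim r^{3(\operatorname{Re}s-\frac12-\varepsilon)+\beta_0}.$$
Take $\beta=\beta_0/6$ and $\varepsilon=\beta_0/12$. If $\operatorname{Re}s\ge\frac12-\beta$, the right side is $O(r^{\beta_0/4})$. This is impossible for large $|\operatorname{Im}s|$. Theorem 2 follows, and with it Theorem 1. ∎
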